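\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{A finitely presented uniformly non--amenable torsion group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a finitely presented $2$--group whose left regular
representation has a spectral gap independent of the finite
generating set. Thus the von Neumann--Day problem has a negative
answer even if finite presentability and uniform non--amenability
are required together. As consequences of the construction, we
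obtain a finitely presented torsion group of uniform exponential
growth and a finitely presented nil algebra of exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group with a finite generating set $X$, acting on
$\ell^2(\Gamma)$ by left translations. Put
$$\alpha(\Gamma,X)=\inf_{\|v\|=1}\ \max_{x\in X}\|xv-v\|,\qquad
\alpha(\Gamma)=\inf_X\alpha(\Gamma,X),$$
where $X$ runs over all finite generating sets. By Hulanicki's
theorem \cite{Hu}, $\Gamma$ is non--amenable exactly when each of
the numbers $\alpha(\Gamma,X)$ is positive. Their infimum may still
be zero \cite{Os1}.

\begin{defn}
A finitely generated group $\Gamma$ is \emph{uniformly
non--amenable} if $\alpha(\Gamma)>0$.
\end{defn}

The von Neumann--Day problem asked whether every non--amenable group
has a non--abelian free subgroup. After the counterexamples of
Ol'shanskii \cite{Ol} and Adian \cite{Ad}, it was strengthened in two
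directions.

The first concerns uniformity. Osin \cite{Os2} proved that free
Burnside groups of large odd exponent are uniformly non--amenable.
Ershov and Jaikin-Zapirain \cite{EJ2} proved the same for
Golod--Shafarevich groups, some of which are torsion. Neither result
provides a finitely presented group without free subgroups.

The second concerns finite presentability. Here the first
counterexample is due to Ol'shanskii and Sapir \cite{OS}, and others
appear in \cite{Iv,LM,O3}. Recently an infinite finitely presented
torsion group with property (T) was constructed in \cite{O1}, and
shown to be virtually a $2$--group in \cite{O2}. As far as we know,
none of these groups has been shown to be uniformly non--amenable.
This leaves the following question.

\begin{quest}
Must a finitely presented uniformly non--amenable group contain a
non--abelian free subgroup?
\end{quest}

We show that such a group need not even contain an element of
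infinite order.

\begin{thm}\label{main}
There exists a finitely presented uniformly non--amenable group
$\Gamma$ with property (T) in which the order of every element is a
power of $2$.
\end{thm}

Let $\gamma_X(n)$ be the size of the ball of radius $n$ in $\Gamma$
with respect to $X$. The group has \emph{uniform exponential growth}
if $\inf_X\lim_n\gamma_X(n)^{1/n}>1$. This property follows from
uniform non--amenability \cite{Sh}.

\begin{cor}
There exists a finitely presented torsion group of uniform
exponential growth.
\end{cor}

As in \cite{O1}, our group has finite index in a Steinberg group over
a finitely presented graded algebra $B$ whose positive part is nil.
Uniformity comes from a module on which every subspace expands, so
$B$ has to grow exponentially. The algebra $R$ of \cite{O1} grows
subexponentially (Corollary \ref{subexp}), and most of our work is
the construction of $B$. It has the following by--product.

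\begin{thm}\label{nil}
There exists a finitely presented graded nil $\F$--algebra of
exponential growth.
\end{thm}

In Section 2 we build a recursively presented nil algebra $C$ with
an expanding module. In Section 3 we let a machine impose the
relations of $C$. The machine needs blank space, and we show how to
extract arbitrarily much of it from long words. This fails for words
containing a high power of one letter, and we dispose of those by
taking a Segre product with $R$. In Section 4 we pass to groups.
There we use Osin's method \cite{Os2} of bounding $\alpha(\Gamma,X)$
by means of elements of bounded $X$--length. The use of finite
$p$--quotients to obtain uniformity goes back to \cite{BG,EJ2}.

\section{Constructing an expanding module}

All vector spaces and algebras are over $\F$. From now on a graded
algebra $A=\bigoplus_{n\ge0}A_n$ has $A_0=\F$, and
$A_+=\bigoplus_{n>0}A_n$. A ring is \emph{matrix--nil} if every square
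matrix over it is nilpotent. The next lemma collects what we need
from \cite[Proposition 2.2 and Theorem 3.7]{O1}; see also
\cite[Propositions 2.1 and 2.2]{O2}.

\begin{lem}[\cite{O1}]\label{R}
There is an infinite--dimensional finitely presented graded algebra
$R$, generated in degree $1$, such that $R_+$ is matrix--nil. It is
the first term of a sequence of graded algebras
$R=A^{0},A^{1},\ldots$ with the following properties, where
$h_j=h_0D^j$, and $c$, $h_0$, $D\ge2$ are fixed positive integers.

1) $A^j$ is generated by at most $2^{ch_j}$ letters of degree $1$.

2) There is a homomorphism $\epsilon_j\colon A^{j+1}\to A^j$ taking
letters to words of length $L_j=2^{h_j+1}+1$.

3) Every sufficiently long nonzero word of $A^j$ equals
$u\,\epsilon_j(w)\,u'$ for some words $u,w,u'$, where the lengths of
$u,u'$ are bounded in terms of $j$.
\end{lem}

\begin{cor}\label{subexp}
$\dim R_n=2^{o(n)}$.
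\end{cor}

\begin{proof}
Let $g_j=\limsup_n n^{-1}\log_2\dim A^j_n$. By 2) and 3),
$g_j\le g_{j+1}/L_j$. Hence $g_0\le g_j\le ch_{j+1}/L_j$, which tends
to $0$.
\end{proof}

\begin{defn}
A set $Z$ of linear maps $Y\to Y'$ is \emph{$\lambda$--expanding} if
$\dim\sum_{z\in Z}zW\ge\lambda\dim W$ for every finite--dimensional
subspace $W\subseteq Y$.
\end{defn}

\begin{lem}\label{tensor}
If $Z$ is $\lambda$--expanding, then so is the set of maps
$z\otimes1\colon Y\otimes H\to Y'\otimes H$, for any vector space $H$.
\end{lem}

\begin{proof}
We may assume that $H$ has a finite basis $\eta_1,\eta_2,\ldots$. For
$W\subseteq Y\otimes H$, let $W_i\subseteq Y$ consist of the
$\eta_i$--coefficients of those elements of $W$ that involve only
$\eta_1,\ldots,\eta_i$. Then $\dim W=\sum_i\dim W_i$. For
$W'=\sum_z(z\otimes1)W$ we have $W'_i\supseteq\sum_z zW_i$.
\end{proof}

Fix $m=4\dim R_7$. Let $V$ have basis $v_1,\ldots,v_m$, and let $F$
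be the free algebra on this basis. The goal of this section is the
following.

\begin{thm}\label{C}
There are a recursively presented graded quotient $C$ of $F$ and a
graded left $C$--module $Q$, generated by $Q_0=\F$, such that
$R\otimes C_+$ is matrix--nil and $V\colon Q_k\to Q_{k+1}$ is
$m/2$--expanding for every $k\ge0$.
\end{thm}

Following Golod \cite{Go}, we will kill a high power of every matrix.
Imposing relations along prescribed blocks of positions is also a
familiar device; compare \cite{LS}. By the \emph{coefficients} of a
matrix over $R\otimes F$ we mean the homogeneous components of the
elements of $F$ that appear when its entries are expanded in a
homogeneous basis of $R$.

\begin{lem}\label{slices}
Let $T\in\Mat_d(R\otimes F_+)$. There are subspaces
$S(n)\subseteq F_n$, computable from $T$ and $n$, such that
$\dim S(n)=2^{o(n)}$ and every coefficient of degree $i+n+j$ of any
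power of $T$ lies in $F_iS(n)F_j$.
\end{lem}

\begin{proof}
Write $T=\sum_uT_u\otimes u$, where $u$ runs over words of length
between $1$ and $c$, and $T_u\in\Mat_d(R_{\le c})$. Let $Y_n$ be the
span of the coefficients of $T^0,\ldots,T^n$. Its dimension is at most
$d^2(n+1)(cn+1)\dim R_{\le cn}=2^{o(n)}$. Let $S(n)$ be the part of
degree $n$ of $F_{\le c}Y_nF_{\le c}$.

For $n\le c$ we have $S(n)=F_n$. For $n>c$, expand a power of $T$ and
group together the terms that have the same initial and final factors
$T_u\otimes u$, namely those not lying entirely within the middle $n$
positions. In each group the remaining factors add up to a component
of some $T^k$, $k\le n$, homogeneous in $F$. They cover the middle
positions except for fewer than $c$ at each end.
\end{proof}

A \emph{strip} of length $n$ is a nonzero graded quotient
$U=U_0\oplus\dots\oplus U_n$ of the left module $F/F_{>n}$. Its
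\emph{top} is $U_n$. We call $U$ \emph{expanding} if
$V\colon U_k\to U_{k+1}$ is $m/2$--expanding for all $k<n$. The strip
$\F\oplus V$ is called the \emph{free letter}.

The concatenation $U*U'$ agrees with $U$ up to degree $n$. Its
component of degree $n+k$ is $U'_k\otimes U_n$, with $V$ acting on the
first factor. Concatenation is associative and compatible with
quotients. It preserves expansion by Lemma \ref{tensor}.

We give the free letter the \emph{weight} $2/m$, and any other strip
the weight $1+\dim U_n$. The weight of a given decomposition
$U^1*\dots*U^r$ is the product of the weights of its pieces.

\begin{lem}\label{window}
Let $\Pi=U^1*\dots*U^r$ be a decomposition of weight $\theta$ into
expanding strips. Let $S$ be a subspace of the top of $\Pi$ with
$\theta\dim S<1$. Then $\Pi$ has an expanding quotient strip of the
same length in which $S$ vanishes.
\end{lem}

\begin{proof}
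Let $H_i$ and $\theta_i$ be the top and the weight of $U^i$. Put
$P_0=\F$ and $P_i=H_i\otimes P_{i-1}$. Consider sequences of subspaces
$J_i\subseteq P_i$ with $H_i\otimes J_{i-1}\subseteq J_i$ and
$S\subseteq J_r$. Put $D_0=J_0$ and $D_i=J_i/(H_i\otimes J_{i-1})$.
Choose a sequence minimizing
$$\sum_{i=0}^r\theta_1\cdots\theta_i\dim D_i .$$
The sequence $(0,\ldots,0,S)$ shows that the minimum is less than $1$.
Hence $J_0=0$.

Let $W\subseteq P_{i-1}/J_{i-1}$. Enlarge $J_{i-1}$ to the preimage of
$W$, and enlarge the later terms as little as possible. Then
$\dim D_{i-1}$ increases by $\dim W$, while $\dim D_i$ decreases by
$\dim(D_i\cap(H_i\otimes W))$. Each later $D_l$ is replaced by a
quotient. By minimality,
\begin{equation}\label{min}
\theta_i\dim\bigl(D_i\cap(H_i\otimes W)\bigr)\le\dim W .
\end{equation}

Suppose that $U^i$ is not the free letter. Every vector of $D_i$ lies
in some $H_i\otimes W$ with $\dim W\le\dim H_i<\theta_i$. So
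(\ref{min}) forces $D_i=0$. In the quotient of $\Pi$ by the submodule
generated by the $J_l$, this piece therefore becomes
$U^i\otimes(P_{i-1}/J_{i-1})$, which expands by Lemma \ref{tensor}.
If $U^i$ is the free letter, then (\ref{min}) says that the image of
$V\otimes W$ in $P_i/J_i$ has dimension at least $(m/2)\dim W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Enumerate the square matrices $T_1,T_2,\ldots$ over $R\otimes F_+$,
and let $S_j(n)$ be given by Lemma \ref{slices} for $T_j$. We define
strips $\Pi_j$, each with a decomposition of weight less than $1$ into
expanding strips. Let $\Pi_0$ be the free letter.

Suppose that $\Pi_{j-1}$ has length $l$ and weight $\theta<1$. Choose
$a\ge1$ with $\theta^a\dim S_j(al)<1$. By Lemma \ref{window}, the
$a$--fold concatenation $\Pi_{j-1}^{*a}$ has an expanding quotient
$\Omega_j$ in which $S_j(al)\cdot1=0$. Put
$\Pi_j=\Pi_{j-1}^{*a'}*\Omega_j$, with $\Omega_j$ counted as one piece
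and with $a'\ge1$ so large that the weight is less than $1$. Each
$\Pi_j$ extends the previous one. Let $Q$ be their union.

By induction, every $\Pi_i$ with $i\ge j$ is a quotient of a
concatenation of copies of $\Pi_j$. So $Q$ is a quotient of
$\Pi_j*\Pi_j*\cdots$. In this module, $S_j(al)$ annihilates each
component at which a copy of $\Omega_j$ starts. Let $n_j$ be twice the
length of $\Pi_j$. Any $n_j$ consecutive positions contain a whole
copy of $\Omega_j$, and all coefficients of $T_j^{n_j}$ have degree at
least $n_j$. By Lemma \ref{slices} they annihilate $Q$.

Let $C$ be the quotient of $F$ by the coefficients of all the
$T_j^{n_j}$. Since $R$ is graded and finitely presented, every choice
above can be made by exhaustive search. Thus $C$ is recursively
presented.
\end{proof}

\section{Constructing a finitely presented nil algebra}

In this section we prove the following result. It implies Theorem
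\ref{nil}, because $\dim B_{7k}\ge\dim N_k\ge2^k$.

\begin{thm}\label{B}
There are a finitely presented graded algebra $B$ with $B_+$
matrix--nil, a subspace $Z\subseteq B_7$, and a left module
$N=\bigoplus_{k\ge0}N_k$ over the subalgebra generated by $Z$, with
the following properties: $N_0=\F$, $N_{k+1}=ZN_k$, and
$Z\colon N_k\to N_{k+1}$ is $2$--expanding for every $k$.
\end{thm}

\subsection*{An infinite list of relations}
Let $\D$ be the algebraic tensor product of unital copies of
$\Mat_5(\F)$ indexed by $i\ge0$. Denote the matrix units of the $i$th
copy by $e^i_{p,q}$, $0\le p,q\le4$. One may think of $\D$ as acting
on a counter with redundant digits.

A \emph{symbol} has a \emph{level} $i\ge0$ and a \emph{type}, which is
\emph{active} or \emph{idle}. It also carries labels as follows. Its
\emph{image} in $\D\otimes F$ is the product of the corresponding
factors.
$$
\begin{array}{l|l|l}
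\text{symbol}&\text{label}&\text{factor}\\ \hline
\text{of level }0&a\in\{1,\ldots,m\}&v_a\\
\text{of level }i\ge1&p\in\{2,3,4\}&e^{i-1}_{p,p-2}\\
\text{active, of level }i\ge0&q\in\{0,1,2,3\}&e^i_{q,q+1}
\end{array}
$$
Thus an idle symbol has one label and an active symbol has two. For an
idle symbol $\sigma$, let $\sigma[q]$ be the active symbol obtained by
adding the label $q$. Let $\iota_i(p)$ be the idle symbol of level
$i\ge1$ with label $p$.

The type and the labels of a symbol form its \emph{tag}. There are
finitely many tags, and the tag tells whether the level is $0$. Let
$\Delta$ be the alphabet consisting of the tags and three more letters
$b,\#,t$. We identify a symbol of level $i$ and tag $h$ with the word
$$hb^i\#\quad\text{if it is active},\qquad
hb^{2i+5}\#\quad\text{if it is idle}.$$
A word is \emph{regular} if it is a product of symbols and letters
$t$. We extend the image multiplicatively to regular words by sending
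$t$ to $1$. Projecting $F$ onto $C$ and sending all other words to
$0$, we get a linear map
$\varphi\colon\F\langle\Delta\rangle\to\D\otimes C$.

Consider the following relations, where the $\sigma$'s are symbols.
\begin{enumerate}
\item[(R0)] $xy=0$ for letters $x,y\in\Delta$, unless either
$x\in\{\#,t\}$ and $y$ is $t$ or a tag, or $x$ is $b$ or a tag and
$y\in\{b,\#\}$.
\item[(R1)] $hb^n\#=0$ if $h$ is a tag and this word is not a symbol.
\item[(R2)] $t\sigma=\sigma t$.
\item[(R3)] $\sigma_1\sigma_2=0$ if its image is zero. Also
$\sigma_1\sigma_2=\sigma_3\sigma_4$ if the two sides have the same
image and the same multiset of pairs (level, type).
\item[(R4)] For idle $\sigma,\sigma'$ of the same level $i$,
$$\sigma\sigma'=t\sum_{q=0}^2\sigma[q]\,\sigma'[q+1]\,\iota_{i+1}(q+2)
+t\sum_{q=3}^4\iota_{i+1}(q)\,\sigma[q-2]\,\sigma'[q-1].$$
\item[(R5)] $\rho t^s=0$, where $s\ge0$ and $\rho$ is a homogeneous sum
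of regular words with $\varphi(\rho)=0$.
\end{enumerate}
All these relations are homogeneous. In (R4) both sides have degree
$4i+14$. The image of the $q$th summand there is that of
$\sigma\sigma'$ multiplied by $e^i_{q,q}$, so the two sides have the
same image.

The map $\varphi$ vanishes on the ideal $I$ generated by (R0)--(R5).
Indeed, no regular word contains a word from (R0) or (R1). The other
relations involve only nonempty regular words $w$, and $uwu'$ is
regular if and only if $u$ and $u'$ are.

The next lemma produces the blank space, in the form of letters $t$.

\begin{lem}\label{space}
Let $E$ be an algebra generated by $t$ and the symbols in which
(R2)--(R4) hold. Then every finitely generated subalgebra of $E/tE$ is
finite--dimensional.
\end{lem}

\begin{proof}
We prove two assertions by induction on $i$.

$(\mathrm a_i)$ Let $\sigma,\sigma'$ have level $i$ and let $w$ be a
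product of symbols of lower levels. Then $\sigma w\sigma'$ is zero or
equals $w_1\sigma_1\sigma_1'w_2$. Here $w_1,w_2$ are products of
symbols of lower levels, and $\sigma_1,\sigma_1'$ differ from
$\sigma,\sigma'$ at most in the labels $p$.

$(\mathrm b_i)$ In a nonzero product of symbols of levels at most $i$,
the labels $q$ of successive active symbols of level $i$ increase by
$1$.

Assertion $(\mathrm a_0)$ is trivial. Assume $(\mathrm a_i)$. By (R3),
an active symbol can hand over its type and its label $q$ to an
adjacent idle symbol of the same level. Alternating such exchanges
with $(\mathrm a_i)$, we can make two successive active symbols of
level $i$ adjacent without changing their labels $q$. Now (R3) gives
$(\mathrm b_i)$.

Assume $(\mathrm b_{i-1})$. We prove $(\mathrm a_i)$ by induction on
the number $r$ of active symbols of level $i-1$ in $w$. All other
symbols of $w$ commute with the symbols of level $i$ by (R3), which
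settles the case $r=0$. Let $r>0$ and $\sigma w\sigma'\ne0$, and let
$p,p'$ be the labels of $\sigma,\sigma'$. By $(\mathrm b_{i-1})$ and
(R3), the $r$ active symbols have labels $q=p-2,p-1,\ldots,p'-1$.

If $p\le3$, then (R3) moves $\sigma$ past the first of them, since
$$e_{p,p-2}\,e_{p-2,p-1}=e_{p,p+1}\,e_{p+1,p-1}.$$
If $p=4$, then $p'=r+2\ge3$, and (R3) moves $\sigma'$ past the last of
them, since
$$e_{p'-1,p'}\,e_{p',p'-2}=e_{p'-1,p'-3}\,e_{p'-3,p'-2}.$$
In both cases $r$ decreases. This proves $(\mathrm a_i)$.

Now take a product of symbols of levels at most $i$ that is not in
$tE$. By $(\mathrm b_i)$ it has at most four active symbols of level
$i$. It has at most one idle symbol of level $i$, since two could be
made adjacent as above, and then (R4) would apply. So it has at most
five symbols of level $i$. By induction it has fewer than $6^{i+1}$
symbols in all. There are finitely many symbols of each level, and the
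lemma follows.
\end{proof}

\subsection*{A machine printing the relations}
A \emph{machine} has finitely many states, some of them
\emph{initial}, and $k$ counters. A \emph{configuration} consists of a
state, a length $L\ge1$, and counter values $0\le c_r\le L$. Each
state has one instruction of the following kinds, which also names the
next state or states.
\begin{itemize}
\item Try to increase, or to decrease, $c_r$ by $1$ within $[0,L]$.
The next state depends on whether this succeeds.
\item Branch to two states.
\item Reject.
\item Print a letter of $\Delta$, replace $L$ by $L-1$, and replace
each $c_r$ by $\min(c_r,L-1)$. If $L$ was $1$, the run ends. It
accepts if the letter is $\#$ or $t$, and rejects otherwise.
\end{itemize}
If all runs from a configuration are finite, its \emph{value} is the
sum of the words printed by the accepting runs. This is an element of
$\F\langle\Delta\rangle$ of degree $L$. Below we identify a relation
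with the sum of its two sides.

\begin{lem}\label{machine}
There is a machine all of whose runs, from all configurations, are
finite, and whose initial configurations have values in $I$. These
values include all of (R1)--(R4), and include $\rho t^s$ for every
$\rho$ as in (R5) and some $s$.
\end{lem}

\begin{proof}
At first we require finiteness only for runs from initial
configurations. The instructions allow us to clear, copy, add and
compare numbers not exceeding $L$, and to compare them with $L$.

The relations (R1)--(R4) fall into finitely many families of the
following kind. A member is a sum of a fixed number of words
$x_1^{n_1}\cdots x_l^{n_l}$. The letters are fixed, and the exponents
are affine functions, with nonnegative integer coefficients, of at
most two nonnegative parameters. For (R3) this holds because the
conditions depend only on the tags and on whether the differences of
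levels are $\le-2$, $-1$, $0$, $1$ or $\ge2$.

Each family gets an initial state. The machine reads the parameters
from two counters and clears the others. It rejects unless the degree
of the relation is $L$. It then branches over the words, stores for
each $j$ the number $n_{j+1}+\dots+n_l$, and prints $x_j$ until $L$
has dropped to that number.

Since $C$ is recursively presented, the elements $\rho$ in (R5) can be
effectively enumerated as $\rho_1,\rho_2,\ldots$. Counter programs
compute all recursive functions \cite{Mi}. So there is a program with
unbounded counters which, on input $n$, branches over the words of
$\rho_n$ and prints them. Its counters stay below a computable bound
$\beta(n)$. From one more initial state, our machine reads $n$ and
computes $\beta(n)+\deg\rho_n+1$, rejecting if an increase fails. It
then runs the program, which now has enough room, and prints $t$ until
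the run ends. The value is $0$ or $\rho_nt^{L-\deg\rho_n}$, and it is
the latter for all large $L$.

Finally we add a clock. Let the machine have $K$ states and $k$
counters so far. A run from an initial configuration cannot repeat a
configuration, so it makes at most $K(L+1)^k$ consecutive steps without
printing. We count these steps with $k$ new counters and a finite
register in the state, and reject on overflow. The clock is reset at
the start and after each printed letter. This does not change the
values of initial configurations. The routines that advance and reset
the clock terminate from any of their states, whatever the counters
contain. Hence every run from any configuration either stops or prints
after finitely many steps, and it can print at most $L$ times.
\end{proof}

\subsection*{A finite presentation}
We encode this machine by local relations, in the usual manner of Post
and Markov. A configuration is written as a word of $L$ \emph{cells}.
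Each cell carries $k$ bits, and its $r$th bit is $1$ if and only if it
is among the last $c_r$ cells. One cell, chosen arbitrarily, is marked
as the \emph{head} and carries the state. The cells before it are
marked \emph{left} and those after it are marked \emph{right}. Each
cell also records whether it is \emph{first} and whether it is
\emph{last}. Let $\Lambda$ be the finite alphabet consisting of
$\Delta$ and all cells that occur in this way.

A pair $xy$ of letters of $\Lambda$ is \emph{admissible} in two cases.
\begin{itemize}
\item $x$ is in $\Delta$ or is a last cell, and $y$ is in $\Delta$ or is
a first cell.
\item $x$ is a cell that is not last, $y$ is a cell that is not first,
no bit decreases from $x$ to $y$, and the marks are (left, left),
(left, head), (head, right) or (right, right).
\end{itemize}
Call a word \emph{complete} if it is a product of configurations and
letters of $\Delta$. Equivalently, all its adjacent pairs are
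admissible, it begins with a letter of $\Delta$ or a first cell, and it
ends with a letter of $\Delta$ or a last cell. Values extend
multiplicatively to complete words, each letter of $\Delta$ being its
own value.

Let $M$ be the algebra generated by $\Lambda$, in degree $1$, with the
following relations.
\begin{enumerate}
\item[(M1)] The relations (R0) hold, and inadmissible pairs are zero.
\item[(M2)] The head can move: in an admissible pair, the marks (head,
right) may be replaced by (left, head), with the same state.
\item[(M3)] Instructions are executed as described below.
\item[(M4)] A cell carrying an initial state is zero.
\end{enumerate}
To increase $c_r$, place the head on the last cell whose $r$th bit is
$0$ and flip that bit. Failure is detected by a head on the first cell
with $r$th bit $1$. Decreasing is symmetric. For the other
instructions, place the head on the first cell. Branching produces the
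sum of two words, and rejection produces $0$. Printing replaces the
first cell by the printed letter and makes the next cell, if any, the
first cell and the head.

In each case the relation (M3) equates the subword formed by the head
and its neighbours in the configuration with the result of the step.
Such subwords have length at most $3$. So $M$ is graded and finitely
presented.

Let $E\subseteq M$ be the unital subalgebra generated by $t$ and the
symbols. The letters $\#$, $t$ and the last cells will be called
\emph{cuts}. A \emph{token} is a word whose last letter is its only
cut.

\begin{lem}\label{M}
1) The element $t$ is central in $E$, and finitely generated
subalgebras of $E/tE$ are finite--dimensional.

2) The map $\varphi$ induces a homomorphism $E\to\D\otimes C$. Every
homogeneous element of its kernel is annihilated by a power of $t$.

3) There is $\kappa$ such that every word without cuts that is nonzero
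in $M$ is, letter by letter, a product of at most $\kappa$ powers of
letters.

4) For every token $w$ there is $\hat w\in E$ of degree $|w|$ such that
$yw=y\hat w$ for all $y\in M\#+Mt$. A word that ends with a cut and
contains another cut lies in $M\#+Mt$.
\end{lem}

\begin{proof}
By (M2), (M3) and induction on the length of the longest run, every
configuration equals its value in $M$. By (M4), the relations listed
in Lemma \ref{machine} hold in $M$. So 1) follows from Lemma
\ref{space}.

Send each complete word to its value and every other word to $0$. We
claim that this maps the defining ideal of $M$ into $I$. This is clear
for (M1) and (M4). All words in one relation (M2) or (M3) admit the
same letters on their left and the same letters on their right; this
is why the neighbours of the head were included. Hence, in any
context, either all or none of the resulting words are complete. If
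they are complete, the two sides have the same value by the definition
of values. The claim follows. Since $\varphi(I)=0$, we get a linear
map $M\to\D\otimes C$, which is multiplicative on $E$. The rest of 2)
follows from Lemma \ref{machine}.

By (M1), a nonzero word without cuts consists of a subword of some
$hb^n$ followed by cells. Along these cells the bits and the marks
change monotonically, and only the initial one can be a first cell.
This gives 3).

If a token $w$ follows a cut and all pairs are admissible, then $w$ is
complete. It therefore equals a sum of words over $\Delta$ ending with
$\#$ or $t$. This gives the second assertion of 4). By (R0) and (R1),
the words of this sum that are not regular vanish after multiplication
by $\#$ or $t$ on the left. Let $\hat w$ be the sum of the regular
ones. If $w$ is not complete, put $\hat w=0$.
\end{proof}

\subsection*{The Segre product}
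Put
$$B=\bigoplus_{n\ge0}R_n\otimes M_n .$$
This algebra is generated by $R_1\otimes M_1$. Its relations are
obtained by tensoring each defining relation of one factor with all
words of the same degree in the other factor. Thus $B$ is finitely
presented.

\begin{lem}\label{Bnil}
$B_+$ is matrix--nil.
\end{lem}

\begin{proof}
Let $T\in\Mat_d(B_+)$. Write $T=\sum_uT_u\otimes u$, where $u$ runs
over words in $\Lambda$ with $1\le|u|\le c$ and
$T_u\in\Mat_d(R_{|u|})$. Multiplying out without using the relations of
$M$, we get $T^n=\sum_wT^{(n)}_w\otimes w$.

\emph{Step 1: long powers of a letter.} For $x\in\Lambda$ put
$S_x=\sum_jT_{x^j}\in\Mat_d(R_+)$. By Lemma \ref{R} there is $\nu$ with
$S_x^\nu=0$ for all $x$. Suppose that $w$ contains $x^{(\nu+2)c}$, and
fix an occurrence. In the sum defining $T^{(n)}_w$, group the terms
that have the same initial and final factors, namely those not lying
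entirely within this occurrence. In each group the remaining factors
add up to a homogeneous component of $S_x^j$ for some $j\ge\nu$. So
$T^{(n)}_w=0$.

By Lemma \ref{M}, 3), there is therefore an $l$ with the following
property. Call a word \emph{bad} if it has $l$ consecutive letters
none of which is a cut. Then $T^{(n)}_w\otimes w=0$ for all bad $w$ and
all $n$.

\emph{Step 2: passing to $E$.} As in \cite{O1}, we read tokens with a
weighted automaton. Let $O$ be the finite set of words of length less
than $l$ without cuts, including the empty word $\varnothing$. For
$x\in\Lambda$ define an $O\times O$ matrix $\tau(x)$ over $E$ by
$$\tau(x)_{o,\,ox}=1\quad\text{if }ox\in O,\qquad
\tau(x)_{o,\varnothing}=\widehat{ox}\quad\text{if $x$ is a cut},$$
all other entries being zero. Extend $\tau$ multiplicatively to words.
By Lemma \ref{M}, 4), for $y\in M\#+Mt$ and $o\in O$ we have
\begin{equation}\label{auto}
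\sum_{o'\in O}y\,\tau(w)_{o,o'}\,o'=
\begin{cases}0&\text{if $ow$ is bad,}\\ yow&\text{otherwise.}\end{cases}
\end{equation}

Let $\widetilde T=\sum_uT_u\otimes\tau(u)$, a square matrix over
$R_+\otimes E$. By Step 1,
$$T^{2l+n}=\sum_{uw\text{ not bad}}T^{(2l)}_uT^{(n)}_w\otimes uw .$$
Each $u$ contributing here has length at least $2l$, and so contains
at least two cuts. Thus $u=yo$, where $y$ ends with a cut,
$y\in M\#+Mt$ and $o\in O$. For fixed $u$, formula (\ref{auto})
expresses the sum over $w$ linearly in the blocks
$(\widetilde T^n)_{o,o'}$. So it suffices to show that $\widetilde T$
is nilpotent.

\emph{Step 3: nilpotence of $\widetilde T$.} Modulo $t$, the entries of
$\widetilde T$ lie in the tensor product of $R_+$ with a
finite--dimensional algebra. This product embeds in a matrix ring over
$R_+$. Hence some power $\widetilde T^{n_1}$ is divisible by $t$.

Since $\D$ is a union of matrix algebras, we may regard
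$\varphi(\widetilde T)$ as a matrix over $R_+\otimes C$. It is
nilpotent modulo $C_+$ by Lemma \ref{R}, and hence nilpotent by Theorem
\ref{C}. Let $\varphi(\widetilde T^{n_2})=0$. In the block $(o,o')$ of
$\widetilde T^{n_2}$, a basis element of $R_j$ is accompanied by a
homogeneous element of $E$ of degree $j+|o|-|o'|$. These elements lie
in $\ker\varphi$, so $t^s\widetilde T^{n_2}=0$ for some $s$ by Lemma
\ref{M}, 2). As $t$ is central in $E$, we get
$\widetilde T^{sn_1+n_2}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
It remains to construct $Z$ and $N$. The idle symbols
$x_1,\ldots,x_m$ of level $0$ have degree $7$, and
$\varphi(x_a)=1\otimes v_a$. So the subalgebra they generate in $M$
acts on $Q$, with $x_a$ acting as $v_a$.

Let $P$ be the quotient of $R$ by the graded left ideal
$\{f: R_nf=0\text{ for some }n\}$. This ideal does not contain $1$,
because $R$ is infinite--dimensional. No nonzero element of $P$ is
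annihilated by $R_7$. Put
$$Z=R_7\otimes\operatorname{span}(x_1,\ldots,x_m),\qquad
N_k=P_{7k}\otimes Q_k .$$
Let $W\subseteq N_k$. The maps $f\otimes1$, where $f$ runs over a basis
of $R_7$, have no common kernel. So one of them has rank at least
$\dim W/\dim R_7$ on $W$. By Theorem \ref{C} and Lemma \ref{tensor},
$$\dim ZW\ge\frac m2\cdot\frac{\dim W}{\dim R_7}=2\dim W. \qedhere$$
\end{proof}

\section{From expansion to uniform non--amenability}

Let $B$, $Z$, $N$ be as in Theorem \ref{B}. Put $G=1+\Mat_5(B_+)$ and
$G_k=1+\Mat_5(B_{\ge k})$. Since $(1+T)^{2^n}=1+T^{2^n}$, the set $G$
is a group in which every element has order a power of $2$. Each
quotient $G/G_k$ is finite. The graded restricted Lie algebra
$\mathfrak g=\bigoplus G_k/G_{k+1}$ is $\Mat_5(B_+)$, with the
commutator and squaring operations. Let $u(\mathfrak g)$ be its
restricted enveloping algebra. The relation between amenability of
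groups and of such algebras is studied in \cite{BG,Ba}.

Filter $\F[G]$ by the ideals $I_k$ spanned by the products
$(g_1-1)\cdots(g_r-1)$ with $g_i\in G_{k_i}$ and $\sum k_i\ge k$. The
following is a case of the theorem of Jennings and Lazard
\cite{Je,La}.

\begin{lem}\label{JL}
We have $\bigcap I_k=0$, and the maps
$gG_{k+1}\mapsto g-1+I_{k+1}$ extend to an isomorphism
$u(\mathfrak g)\to\gr\F[G]$.
\end{lem}

\begin{proof}
The maps respect brackets and squares, so they extend to a surjective
homomorphism. For the finite $2$--group $G/G_s$ the corresponding
filtration ends in $0$. The corresponding surjection is then bijective,
since both sides have dimension $|G/G_s|$. This gives injectivity in
degrees less than $s$. Finally, every finite subset of $G$ embeds in
some $G/G_s$, so $\bigcap I_k=0$.
\end{proof}

Let $B'=\bigoplus_kZ^k$ be the subalgebra generated by $Z$, and write
$N=B'/K$ for a graded left ideal $K\subseteq B'_+$. From now on
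$e_{ij}$ are the matrix units of $\Mat_5(B)$. For $f\in B'_+$ put
$h(f)=f(e_{11}+e_{33})$. Choose $z_0\in Z\setminus K$. Let
$\mathcal Y\subseteq\mathfrak g_7$ consist of $z_0e_{12}$ and the
elements $h(z)$, where $z$ runs over a basis of $Z$.

\begin{lem}\label{Lie}
For every finite--dimensional subspace $U\subseteq u(\mathfrak g)$ we
have $\dim(U+\mathcal YU)\ge2\dim U$.
\end{lem}

\begin{proof}
Put $\mathfrak a=B'_+e_{12}$ and $\mathfrak h=h(B'_+)$. Then
$\mathfrak l=\mathfrak a\oplus\mathfrak h$ is a restricted subalgebra.
The bracket and the squaring vanish on $\mathfrak a$, and
$[h(f),f'e_{12}]=ff'e_{12}$. By the Poincar\'e--Birkhoff--Witt theorem,
$u(\mathfrak g)$ is a free left $u(\mathfrak l)$--module. By Lemma
\ref{tensor} we may therefore assume that
$$U\subseteq u(\mathfrak l)=u(\mathfrak a)\otimes u(\mathfrak h).$$
Here $u(\mathfrak a)$ is the polynomial algebra on a basis of
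$\mathfrak a$, modulo the squares of the variables.

Identify $\mathfrak a$ with $B'_+$, and identify $N_k$, for $k\ge1$,
with a complement of $K\cap Z^k$ in $Z^k$. Put
$$\mathcal F_k=u(K\oplus N_1\oplus\dots\oplus N_k)\otimes u(\mathfrak h)
\quad(k\ge0),\qquad\mathcal F_{-1}=0 .$$
For $k\ge1$ and a basis $(n_i)$ of $N_k$, consider the map
$$\partial\colon\mathcal F_k\to N_k\otimes\mathcal F_k,\qquad
\partial\xi=\sum_in_i\otimes\frac{\partial\xi}{\partial n_i}.$$
Since all monomials are square--free, its kernel is $\mathcal F_{k-1}$.

Left multiplication by $h(z)$, $z\in Z$, is the sum of a derivation of
the factor $u(\mathfrak a)$ and a multiplication in the factor
$u(\mathfrak h)$. As $ZK\subseteq K$, it maps $\mathcal F_k$ into
$\mathcal F_{k+1}$. Modulo $\mathcal F_k$, only the derivatives of the
variables from $N_k$ survive. Thus, for $\xi\in\mathcal F_k$, the class
of $h(z)\xi$ is
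\begin{equation}\label{der}
(z\otimes1)\,\partial\xi\ \in\ N_{k+1}\otimes\mathcal F_k\ \subseteq\
\mathcal F_{k+1}/\mathcal F_k .
\end{equation}

Let $d_k=\dim(U\cap\mathcal F_k)/(U\cap\mathcal F_{k-1})$, and define
$d'_k$ in the same way for $U+\mathcal YU$. By (\ref{der}), Theorem
\ref{B} and Lemma \ref{tensor}, we have $d'_{k+1}\ge2d_k$ for $k\ge1$.
Clearly $d'_0\ge d_0$. Multiplication by $z_0e_{12}$ embeds
$\mathcal F_0$ in $\mathcal F_1/\mathcal F_0$, so $d'_1\ge d_0$. Adding
these inequalities proves the lemma.
\end{proof}

\begin{cor}\label{double}
Let $Y\subseteq G_7$ be any set of representatives for
$\mathcal Y\subseteq G_7/G_8$. Then $|A\cup YA|\ge2|A|$ for every
finite $A\subseteq G$.
\end{cor}

\begin{proof}
Let $U\subseteq u(\mathfrak g)$ be the space spanned by the leading
terms of the elements of $\operatorname{span}A\subseteq\F[G]$. Define
$U'$ in the same way for $A\cup YA$. By Lemma \ref{JL}, $\dim U=|A|$
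and $\dim U'=|A\cup YA|$. For $y\in Y$, the span of $A\cup YA$ contains
$(y-1)\operatorname{span}A$. Hence $U'\supseteq U+\mathcal YU$, and
Lemma \ref{Lie} applies.
\end{proof}

The last inequality in the next proof is the depth estimate of
\cite[Lemma 3.2]{Os2}.

\begin{lem}\label{uniform}
Let $\Gamma$ be a finitely generated group and $\pi\colon\Gamma\to G$ a
homomorphism. If the image of $\Gamma$ in $G/G_8$ contains
$\mathcal Y$, then
$$\alpha(\Gamma)\ge\frac1{|\mathcal Y|\,|G/G_8|}.$$
\end{lem}

\begin{proof}
Let $X$ be a finite generating set of $\Gamma$. Each element of
$\mathcal Y$ has a preimage in $\Gamma$ of $X$--length at most
$|G/G_8|$. Let $Y$ consist of one such preimage for each element. By
Corollary \ref{double},
$$\sum_{y\in Y}|\pi(y)A\,\triangle\,A|\ge2|A|$$
for all finite $A\subseteq G$. Integrating over level sets, we obtain
$\sum_y\|\pi(y)f-f\|_1\ge2\|f\|_1$ for all nonnegative
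$f\in\ell^1(G)$.

Let $v\in\ell^2(\Gamma)$ be a unit vector, and let $f$ be the
push--forward of $|v|^2$ under $\pi$. Then $\|f\|_1=1$, and
$\|\pi(y)f-f\|_1\le2\|yv-v\|$ by the Cauchy--Schwarz inequality. Hence,
for some $y\in Y$,
$$\frac1{|\mathcal Y|}\le\|yv-v\|\le|G/G_8|\,\max_{x\in X}\|xv-v\|.
\qedhere$$
\end{proof}

We finish with four known facts about the Steinberg group $\St_n(S)$ of
a unital ring $S$. They are applied in the same way in \cite{O1,O2}.
\begin{enumerate}
\item[(a)] If $S$ is finitely presented and $n\ge4$, then $\St_n(S)$ is
finitely presented \cite[Theorem 3]{KM}.
\item[(b)] If $S$ is finitely generated and $n\ge3$, then $\St_n(S)$
has property (T) \cite[Theorem 6.2]{EJ1}.
\item[(c)] If $S$ is local and $n\ge3$, then the kernel of
$\St_n(S)\to GL_n(S)$ is isomorphic to $K_2(S)$ \cite{ST,vdK}.
\item[(d)] If $S=S_0\oplus S_1\oplus\cdots$ is a graded algebra of
prime characteristic $p$, then $K_2(S)=K_2(S_0)\oplus K_2(S,S_+)$, and
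the second summand is a $p$--group \cite[Theorem 0.1]{We}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be the preimage of $G$ under the natural map
$\pi\colon\St_5(B)\to GL_5(B)$. It has finite index in $\St_5(B)$. By
(a) and (b), it is finitely presented and has property (T).

The ring $B$ is local because $B_+$ is nil, and $K_2(\F)=0$. By (c) and
(d), $\ker\pi$ is a $2$--group. Since $G$ is a $2$--group, so is
$\Gamma$.

The group $\pi(\Gamma)$ contains $1+z_0e_{12}$. By Whitehead's lemma,
it also contains
$$\operatorname{diag}\bigl(1+z,\,1,\,(1+z)^{-1},\,1,\,1\bigr)$$
for each $z\in Z$, and this matrix represents $h(z)$ in $G_7/G_8$.
Hence the image of $\Gamma$ in $G/G_8$ contains $\mathcal Y$. By Lemma
\ref{uniform}, $\Gamma$ is uniformly non--amenable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} S.~I. Adian, \emph{Random walks on free periodic groups},
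Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1139--1149.

\bibitem{Ba} L. Bartholdi, \emph{Amenability of \{Lie, Group and Hopf\}
algebras}, arXiv:2609.10373.

\bibitem{BG} L. Bartholdi, R.~I. Grigorchuk, \emph{Lie methods in growth
of groups and groups of finite width}, arXiv:math/0002010.

\bibitem{EJ1} M. Ershov, A. Jaikin-Zapirain, \emph{Property (T) for
noncommutative universal lattices}, Invent. Math. \textbf{179} (2010),
303--347.

\bibitem{EJ2} M. Ershov, A. Jaikin-Zapirain, \emph{Kazhdan quotients of
Golod--Shafarevich groups}, arXiv:0908.3734.

\bibitem{Go} E.~S. Golod, \emph{On nil-algebras and finitely approximable
$p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 273--276.

\bibitem{Hu} A. Hulanicki, \emph{Means and F\o lner condition on locally
compact groups}, Studia Math. \textbf{27} (1966), 87--104.

\bibitem{Iv} S.~V. Ivanov, \emph{Embedding free Burnside groups in
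finitely presented groups}, arXiv:math/0210276.

\bibitem{Je} S.~A. Jennings, \emph{The structure of the group ring of a
$p$-group over a modular field}, Trans. Amer. Math. Soc. \textbf{50}
(1941), 175--185.

\bibitem{vdK} W. van der Kallen, \emph{Injective stability for $K_2$},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{9} (1976), 503--512.

\bibitem{KM} S. Krsti\'c, J. McCool, \emph{Presenting
$GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999),
175--183.

\bibitem{La} M. Lazard, \emph{Sur les groupes nilpotents et les anneaux
de Lie}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{71} (1954), 101--190.

\bibitem{LS} T.~H. Lenagan, A. Smoktunowicz, \emph{An infinite
dimensional affine nil algebra with finite Gelfand--Kirillov dimension},
J. Amer. Math. Soc. \textbf{20} (2007), 989--1001.

\bibitem{LM} Y. Lodha, J.~T. Moore, \emph{A nonamenable finitely
presented group of piecewise projective homeomorphisms}, Groups Geom.
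Dyn. \textbf{10} (2016), 177--200.

\bibitem{Mi} M. Minsky, \emph{Computation: finite and infinite machines},
Prentice--Hall, 1967.

\bibitem{Ol} A.~Yu. Ol'shanskii, \emph{On the question of the existence
of an invariant mean on a group}, Uspekhi Mat. Nauk \textbf{35} (1980),
no.~4, 199--200.

\bibitem{OS} A.~Yu. Ol'shanskii, M.~V. Sapir, \emph{Non-amenable finitely
presented torsion-by-cyclic groups}, arXiv:math/0208237.

\bibitem{O1} OpenAI, \emph{An infinite finitely presented periodic
group}, preprint, September 23, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{An infinite finitely presented residually
finite $2$-group}, preprint, October 5, 2026, github.com/openai/math.

\bibitem{O3} OpenAI, \emph{Thompson's group $F$ is nonamenable},
preprint, September 23, 2026, github.com/openai/math.

\bibitem{Os1} D.~V. Osin, \emph{Weakly amenable groups},
arXiv:1609.03634.

\bibitem{Os2} D.~V. Osin, \emph{Uniform non--amenability of free Burnside
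groups}, arXiv:math/0404073.

\bibitem{Sh} Y. Shalom, \emph{Explicit Kazhdan constants for
representations of semisimple and arithmetic groups}, Ann. Inst. Fourier
\textbf{50} (2000), 833--863.

\bibitem{ST} A.~A. Suslin, M.~S. Tulenbaev, \emph{A theorem on
stabilization for Milnor's $K_2$ functor}, Zap. Nauchn. Sem. LOMI
\textbf{64} (1976), 131--152.

\bibitem{We} C.~A. Weibel, \emph{Module structures on the $K$-theory of
graded rings}, J. Algebra \textbf{105} (1987), 465--483.

\end{thebibliography}

\end{document}
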